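\documentclass{amsproc}
\usepackage{amsmath,amsthm,amssymb}
\def\RR{{\mathbb R}}
\def\ep{\varepsilon}
\def\cZ{{\mathcal Z}}
\def\cS{{\mathcal S}}
\def\cN{{\mathcal N}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Generic discreteness for the singular $p$-Laplacian]{Singular zeros, critical curves and generic discreteness of the spectrum of the singular $p$-Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $1<p<2$ we prove that, on almost every smooth perturbation of a smooth planar Jordan domain, the Dirichlet spectrum of the $p$-Laplacian is discrete and all eigenvalues are simple. This concerns all eigenvalues, variational or not. The linearized operator has a potential which need not be integrable and, for $p\le3/2$, it decouples along closed curves of critical points. We control the first singularity by a Hardy inequality for differences of eigenfunctions. We show, by free boundary methods, that the second one almost never occurs.
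\end{abstract}

\maketitle

{\small{\bf Keywords:} $p$-Laplace operator, nonlinear eigenvalues, generic properties, critical set, free boundary, nonresonance.}

\section{Introduction}

This paper is concerned with the spectrum, that is, the set of all eigenvalues, of
\begin{equation}\label{eq:eig}
\left\{\begin{array}{ll}
-\Delta_p u=\lambda|u|^{p-2}u \quad\text{in }\Omega\\
u\in W^{1,p}_0(\Omega),
\end{array}\right.
\end{equation}
where $\Omega\subset\RR^2$ is a smooth bounded domain and $1<p<2$. An eigenvalue is called simple if any two of its eigenfunctions are proportional.

The spectrum governs the multiplicity theory for $-\Delta_pu=f(x,u)$. Boureanu, Noris and Terracini \cite{BNT} obtain four solutions from sub and supersolutions when the slope of $f$ lies below $\lambda_1$ at infinity and above $\lambda_2$ at the origin. For $p=2$ one goes further by computing the degree or the critical groups of the trivial solution, as in Hofer \cite{Ho}. This starts from the fact that, outside a discrete set, the slope at the origin is not an eigenvalue. For $p\ne2$ this basic fact is missing.

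It is known that $\lambda_1$ is simple and isolated \cite{An,Lq}, that $\lambda_2$ is a mountain pass level \cite{CFG}, and that Ljusternik--Schnirelman theory yields an unbounded sequence of eigenvalues. The problem of bounding the spectrum from above goes back to Fu\v c\'ik, Ne\v cas, Sou\v cek and Sou\v cek \cite{FNSS}. Eigenvalues outside the variational sequence were found by Binding and Rynne \cite{BR} for other boundary conditions, and recently by Bobkov \cite{Bo} for \eqref{eq:eig} with $p>2$ close to $2$. As recalled in \cite{Bo}, even the countability of the spectrum is an open question. For $p=2$, Micheletti \cite{Mi} and Uhlenbeck \cite{Uh} proved that generic domains have simple spectrum, and Saut and Temam \cite{ST} proved generic finiteness for semilinear problems. The proofs in \cite{Uh,ST} rest on the Sard--Smale theorem.

For $p<2$ there is no smooth Fredholm map to which that theorem applies, and the formal linearization has two serious defects. First, its potential $|u|^{p-2}$ is not integrable near a zero of high order, so that the second variation can be $-\infty$. Second, along a curve of critical points its weight $|\nabla u|^{p-2}$ behaves like the distance to the power $(p-2)/(p-1)$. For $p\le3/2$ this is not integrable, and a closed critical curve screens the region that it encloses. For instance, the partial derivatives of a sign changing radial eigenfunction of the disc, cut off outside a critical circle, lie in the kernel and are invisible from the boundary. The same threshold limits the weighted approach to the strong comparison principle, see \cite{Le}.

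Our goal is to prove generic discreteness and simplicity in the whole range $1<p<2$. We replace the Sard--Smale theorem by a study of the secants of the set of eigenpairs, and we treat critical curves as two-sided free boundaries. Several tools are borrowed. Weighted spaces for the linearized operator come from Damascelli and Sciunzi \cite{DS}, and normalized differences of solutions were used by Brasco and Lindgren \cite{BL} for $p>2$. Directional monotonicity is adapted from the obstacle problem \cite{PSU}, and barriers with a variable shift from Caffarelli \cite{Ca}. We also rely on Mercuri's recent planar unique continuation theorem \cite{Me}.

\section{Statement of the main results}

From now on $1<p<2$, $p'=p/(p-1)$, and $\Omega\subset\RR^2$ is a bounded simply connected domain of class $C^\infty$.

\begin{definition}
Let $X_1,X_2,\dots$ be nonzero smooth vector fields on $\RR^2$ whose span is dense in $C^1(\overline\Omega;\RR^2)$, with $\sum_j\|DX_j\|_\infty\le1/2$ and $\sum_j\|X_j\|_{C^l(\RR^2)}<\infty$ for all $l$. For $a\in[-1,1]^{\mathbb N}$ we set
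\[
\Phi_a=\mathrm{id}+\sum_ja_jX_j,\qquad \Omega_a=\Phi_a(\Omega).
\]
``Almost every $a$'' refers to the product of the normalized Lebesgue measures.
\end{definition}

\begin{theorem}\label{th:main}
For almost every $a$, problem \eqref{eq:eig} in $\Omega_a$ has only finitely many eigenvalues in each bounded interval, and all of them are simple.
\end{theorem}

The proof is completed in Section \ref{s:main}. Its main step, proved in Section \ref{s:conn}, is the following.

\begin{theorem}\label{th:conn}
For almost every $a$, the set $\{\nabla u\ne0\}$ is connected for every eigenfunction $u$ of $\Omega_a$.
\end{theorem}

As an application, nonresonance holds for all slopes outside a discrete set.

\begin{corollary}\label{cor}
The domains with discrete and simple spectrum are dense, in the $C^\infty$ sense, among smooth Jordan domains. On such a domain the Ljusternik--Schnirelman eigenvalues are strictly increasing, and for all $\lambda$ outside a closed discrete set:
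\begin{itemize}
\item[(i)] $-\Delta_pu=\lambda|u|^{p-2}u+g$ has a solution in $W^{1,p}_0$ for every $g\in W^{-1,p'}$;
\item[(ii)] if $f$ is continuous and subcritical, and $f(x,t)/(|t|^{p-2}t)\to\lambda$ uniformly as $t\to0$, then $0$ is an isolated solution of $-\Delta_pu=f(x,u)$ in $W^{1,p}_0$.
\end{itemize}
\end{corollary}

Genericity is meant in the sense of measure. We do not prove Baire genericity, and we make no claim about a prescribed domain or about higher dimensions.

\section{Preliminaries}

We write $b(t)=|t|^{p-2}t$, and $A(\xi)$ for the derivative of $\xi\mapsto|\xi|^{p-2}\xi$. The symbols $\lesssim$ and $\approx$ denote inequalities up to positive constants. We often use
\[
\int_0^1|\xi+t(\xi'-\xi)|^{p-2}dt\approx(|\xi|+|\xi'|)^{p-2}.
\]
Eigenfunctions are bounded. Solutions with bounded right hand side satisfy $C^{1,\alpha}$ estimates, in the interior and at a smooth boundary with zero data, also after a smooth change of variables \cite{Li,To}. An eigenfunction is $C^2$ up to the boundary where $\nabla u\ne0$, and smooth where also $u\neq0$. By \cite{CM}, $|\nabla u|^{p-2}\nabla u\in W^{1,2}_{loc}$ whenever $\Delta_pu$ is bounded. Hence $\Delta_pu=0$ a.e.\ on the critical set.

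\begin{proposition}[\cite{Ma}]\label{p:man}
The complex gradient of a nonconstant planar $p$-harmonic function $U$ is quasiregular, with distortion depending only on $p$. Hence each critical point is isolated and has index $-n$ with $n\geq1$, and for balls centered there $\limsup_{r\to0}\sup_{B_r}|\nabla U|/\sup_{B_{r/2}}|\nabla U|\le C(n,p)$.
\end{proposition}

\begin{proposition}[{\cite[Theorem A]{Me}}]\label{p:mer}
Let $u\not\equiv0$ be a $C^{1,\alpha}_{loc}$ solution of $-\Delta_pu=g(x,u,\nabla u)$ in a planar domain, where $g$ is a Carath\'eodory function with $|g(x,t,\xi)|\le C(|t|^{p-1}+|\xi|^{p-1})$. Then $u$ vanishes to finite order at each zero, and each point where $u=0$ and $\nabla u=0$ is isolated in the critical set.
\end{proposition}

\begin{proposition}[\cite{Al}]\label{p:uc}
Let $w\in H^1_{loc}$ solve $\dv(\mathcal A\nabla w)+Vw=0$ in a planar domain, with $\mathcal A$ measurable, locally bounded and locally uniformly elliptic, and $V\in L^q_{loc}$, $q>1$. If $w$ vanishes on a nonempty open set, then $w\equiv0$.
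\end{proposition}

The contingent cone of a set $S$ at $y$ consists of the limits of $t_n(y_n-y)$, with $t_n>0$ and $S\ni y_n\to y$. A vector of $\RR^k\times\RR^k$ is vertical if its first component vanishes.

\begin{lemma}\label{l:sard}
Suppose that at each $y\in S\subset\RR^k\times\RR^k$ the contingent cone lies in a linear space $T(y)$ of dimension at most $k$. Then the points $y$ for which $T(y)$ contains a nonzero vertical vector project onto a null set of the first factor.
\end{lemma}
\begin{proof}
By \cite[Lemma 15.13]{Mt}, $S$ is a countable union of sets $f_i(E_i)$, with $f_i$ Lipschitz on $\RR^k$. At a.e.\ $e\in E_i$ the map $f_i$ is differentiable and $E_i$ has outer density one, so $Df_i(e)\RR^k\subset T(f_i(e))$. If this space contains a nonzero vertical vector, the first component of $f_i$ has zero Jacobian at $e$. The area formula concludes the proof.
\end{proof}

Let $\cZ$ be the set of triples $z=(a,\lambda,u)$, where $u$ solves \eqref{eq:eig} in $\Omega_a$ and $\int|u|^p=1$. We metrize it by $(a,\lambda,u\circ\Phi_a)\in[-1,1]^{\mathbb N}\times\RR\times C^1(\overline\Omega)$. The sets $\cZ\cap\{\lambda\le\Lambda\}$ are compact. We put $\|\alpha\|=\sum_j|\alpha_j|\|X_j\|_{C^1(\RR^2)}$, and $\|\alpha\|_{>k}$ denotes the same sum over $j>k$.

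When $z$ is fixed, we write $\Omega$ for $\Omega_a$ and set $Y_\alpha=\sum_j\alpha_jX_j\circ\Phi_a^{-1}$ and $\Psi_\alpha=\mathrm{id}+Y_\alpha$. If $z'=(a+\alpha,\lambda',u')\in\cZ$, then $v=u'\circ\Psi_\alpha$ solves
\begin{equation}\label{eq:pull}
-\dv \mathbf a_\alpha(x,\nabla v)=\lambda'J_\alpha b(v)\quad\text{in }\Omega .
\end{equation}
Here $J_\alpha=\det D\Psi_\alpha$, $g_\alpha(x,\xi)=J_\alpha|D\Psi_\alpha^{-T}\xi|^p$ and $\mathbf a_\alpha=\frac1p\nabla_\xi g_\alpha$. With $\omega_v=(|\nabla u|+|\nabla v|)^{p-2}$ and $V_v=(|u|+|v|)^{p-2}$, we define
\[
d(z,z')=\|\alpha\|+|\lambda'-\lambda|+\Big(\int_\Omega\omega_v|\nabla(v-u)|^2+V_v(v-u)^2\Big)^{1/2}.
\]
The function $d$ is continuous on $\cZ\times\cZ$, and $\|v-u\|_{H^1_0}\lesssim d(z,z')$ for $z'$ near $z$.

\section{A Hardy inequality at the singular zeros}

Fix $z\in\cZ$ and $1<q<1/(2-p)$. Let $\Sigma=\{x\in\overline\Omega: u=0,\ \nabla u=0\}$. Given $x_0\in\Sigma$, write $B_r=B_r(x_0)\cap\Omega$ and $S(r)=\sup_{B_r}|\nabla u|$.

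\begin{lemma}\label{l:zero}
The set $\Sigma$ is finite, and its points are isolated in the critical set. For $x_0\in\Sigma$, some $\epsilon_0>0$ and all small $\rho\leq r$,
\[
S(2r)\lesssim S(r),\quad S(\rho)\lesssim\Big(\frac\rho r\Big)^{\epsilon_0}S(r),\quad
\Big(r^{-2}\!\!\int_{B_r\setminus B_{r/2}}\!\!|u|^{(p-2)q}\Big)^{1/q}\lesssim(rS(r))^{p-2}.
\]
\end{lemma}
\begin{proof}
If $x_0\in\partial\Omega$, we flatten the boundary conformally and reflect $u$ oddly. The new function solves $-\dv(m^{2-p}|\nabla u|^{p-2}\nabla u)=\lambda m^2b(u)$ with $m>0$ Lipschitz. Thus we may assume that $x_0=0$ is an interior point and that Proposition \ref{p:mer} applies. This gives the first assertion.

The functions $u_r(x)=u(rx)/(rS(r))$ satisfy $|\nabla u_r|\le1$ and $|\Delta_pu_r|\lesssim r$ in the unit ball. The $C^{1,\alpha}$ estimate gives the second inequality, and shows that limits $U$ of $u_r$ as $r\to0$ are $p$-harmonic. If $U$ is nonconstant, Proposition \ref{p:man} and the stability of the degree show that $0$ is its only critical point, with the same index $-n$ as for $u$.

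Call a dyadic radius good if $S(r)\le C_0S(r/2)$. We take $C_0>C(n,p)$ so large that, the order of vanishing being finite, there are infinitely many good radii. Limits along good radii are nonconstant. Hence good radii cannot be followed by arbitrarily long runs of bad ones, since the limit would violate Proposition \ref{p:man}. So for every small $r$ there is a good radius in $[4r,Cr]$. By compactness, $|\nabla u|\gtrsim S(2r)$ on $B_r\setminus B_{r/2}$. This gives the first inequality. It also gives $|\{|u_r|<t\}|\lesssim t$ in the unit annulus, whence the third.
\end{proof}

Since all other zeros are regular, $|u|^{p-2}\in L^q_{loc}(\overline\Omega\setminus\Sigma)$. Moreover, the critical set is null. The set $R=\{x\in\Omega:\nabla u\ne0\}$ contains a collar of $\partial\Omega$, and we denote by $R_0$ the component of $R$ containing this collar.

\begin{lemma}\label{l:hardy}
Let $x_0\in\Sigma$ and let $\ep$ be small. If $z'$ is close enough to $z$, there is a constant $\kappa$, equal to zero if $x_0\in\partial\Omega$, such that
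\begin{equation}\label{eq:hardy}
\int_{B_\ep}V_v(v-u-\kappa)^2\le C\ep^p\int_\Omega\omega_v|\nabla(v-u)|^2 ,
\end{equation}
with $C$ independent of $\ep$ and $z'$. Similarly, if $\varphi\in H^1_0(\Omega)$ and $E=\int|\nabla u|^{p-2}|\nabla\varphi|^2<\infty$, then $\int_{B_\ep}|u|^{p-2}(\varphi-\kappa)^2\le C\ep^pE$ for some $|\kappa|\le CE^{1/2}$.
\end{lemma}
\begin{proof}
Let $\psi=v-u$, let $E$ be the integral on the right of \eqref{eq:hardy}, and let $\psi_r$ be the mean of $\psi$ on $B_r$. Among the radii $2^{-i}\ep$, let $\rho$ be the largest with $\sup_{B_\rho}|\nabla\psi|\ge S(\rho)$. For $z'$ close to $z$ we have $\rho\le\ep/4$. If there is no such radius, set $\rho=0$ and $\psi_0=\psi(x_0)$.

For the radii $r>\rho$ we have $\omega_v\gtrsim S(r)^{p-2}$ on $B_r$, so $\int_{B_r}|\nabla\psi|^2\lesssim S(r)^{2-p}E$. We use the planar Poincar\'e inequality and sum over scales, which is possible by the power decay of $S$. This gives
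\[
\Big(r^{-2}\int_{B_r}|\psi-\kappa|^{2q'}\Big)^{1/q'}\lesssim S(r)^{2-p}E
\quad\text{whenever }|\kappa-\psi_{2\rho}|^2\lesssim S(\rho)^{2-p}E .
\]
Since $V_v\le|u|^{p-2}$, H\"older's inequality and Lemma \ref{l:zero} yield
\[
\int_{B_r\setminus B_{r/2}}V_v(\psi-\kappa)^2\lesssim r^pE.
\]
If $\rho=0$ we take $\kappa=\psi_0$ and sum over $r$. The statement on $\varphi$ is proved in the same way, with $\kappa$ the limit of its means.

Let $\rho>0$ and $S=S(\rho)$. On $B_{2\rho}$ we have $|\nabla v|\lesssim S$, and the oscillation of $\psi$ is at most $o:=C\rho S$. We claim that $\rho|v|^{p-1}\lesssim S^{p-1}$ there. This is clear if $|v(x_0)|\lesssim\rho S$. Otherwise $v$ is comparable to $v(x_0)$, and we test \eqref{eq:pull} with a cutoff. Thus the rescaled function $(v-v(x_0))/(\rho S)$ satisfies a uniform $C^{1,\alpha}$ estimate, and so does $u/(\rho S)$. Hence $|\nabla\psi|\ge S/2$ on a set of measure $\gtrsim\rho^2$ in $B_{2\rho}$. Therefore $E\gtrsim\rho^2S^p$, that is, $o^2\lesssim S^{2-p}E$.

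We may then choose $\kappa=0$ if $|\psi_{2\rho}|\le2o$, which holds at boundary points, and $\kappa=\psi_{2\rho}$ otherwise. As $V_v\le|\psi|^{p-2}$, in both cases $V_v(\psi-\kappa)^2\lesssim o^p$ on $B_{2\rho}$. This ball contributes at most $C\rho^2o^p\lesssim\rho^pE$.
\end{proof}

\section{The linearized problem}

Let $H$ be the Hilbert space of the functions $\varphi\in H^1_0(\Omega)$ with finite norm
$\big(\int|\nabla u|^{p-2}|\nabla\varphi|^2+|u|^{p-2}\varphi^2\big)^{1/2}$. On $H$ we consider
\[
B(w,\varphi)=\int_\Omega A(\nabla u)\nabla w\cdot\nabla\varphi-\lambda(p-1)|u|^{p-2}w\varphi .
\]
The embedding $H\subset L^2(|u|^{p-2}dx)$ is compact. Away from $\Sigma$ this is Rellich's theorem. Near $x_0\in\Sigma$ it follows from Lemma \ref{l:hardy}, because either $|u|^{p-2}$ is integrable there or $\kappa=0$. So $B$ obeys the Fredholm alternative, and its restriction to any closed subspace has a finite dimensional kernel. We call $\cN$ the kernel of $B$, and note that $u\in\cN$.

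For $Y\in C^1(\overline\Omega;\RR^2)$, let $\ell_Y(\varphi)$ be the derivative at $t=0$ of
$\int\mathbf a(x,\nabla u)\cdot\nabla\varphi-\lambda Jb(u)\varphi$,
where $\mathbf a$ and $J$ correspond to $\mathrm{id}+tY$. It is a bounded bilinear form on $C^1\times H$. We write $\ell_\alpha=\ell_{Y_\alpha}$ and
\[
\cS=\{(\alpha,w):\ \alpha\text{ finitely supported},\ w\in H,\ B(w,\cdot)+\ell_\alpha=0\}.
\]

\begin{lemma}\label{l:bd}
Let $K\subset\Omega$ be compact, with $R_0\setminus K$ connected. Let $\phi\in H$ satisfy $B(\phi,\varphi)=0$ and $\ell_Y(\phi)=0$ for all $\varphi$ and $Y$ vanishing near $K$. Then $\phi=0$ in $R_0\setminus K$.
\end{lemma}
\begin{proof}
Take a small disc centered at a point of $\partial\Omega\setminus\Sigma$. For $\zeta\in C^1_c$ of this disc, let $Y=\zeta\nabla u/|\nabla u|^2$. The function $u\circ(\mathrm{id}+tY)$ solves the pulled back equation on compact subsets of $\Omega$. Differentiating in $t$ gives $B(\zeta,\varphi)+\ell_Y(\varphi)=0$ for $\varphi\in C_c^\infty(\Omega)$, and by local approximation in $H^1_0$ for $\varphi=\phi$. So $B(\zeta,\phi)=0$, although $\zeta$ need not vanish on $\partial\Omega$. This means that the zero extension of $\phi$ solves the linearized equation in the whole disc, with the Laplacian outside $\Omega$. Proposition \ref{p:uc} concludes the proof.
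\end{proof}

\begin{lemma}\label{l:dual}
Let $G$ and $G_0$ be bounded linear functionals on $H$ and $C^1(\overline\Omega;\RR^2)$, with $G(w)=G_0(Y_\alpha)$ for all $(\alpha,w)\in\cS$. Then there is $\phi\in H$ with $B(\phi,\cdot)=G$ and $\ell_Y(\phi)=-G_0(Y)$ for all $Y$.
\end{lemma}
\begin{proof}
Since $G$ vanishes on $\cN$, we can solve $B(\phi,\cdot)=G$. Then $\ell_\alpha(\phi)+G_0(Y_\alpha)=0$ for all $\alpha$ such that $\ell_\alpha$ vanishes on $\cN$. Hence this linear form in $\alpha$ equals $\ell_\alpha(\phi_0)$ for some $\phi_0\in\cN$. Replace $\phi$ by $\phi-\phi_0$ and use the density of the fields $Y_\alpha$.
\end{proof}

The next result takes the place of the Fredholm property of the nonlinear problem.

\begin{proposition}\label{p:sec}
Let $z_n=(a+\alpha^n,\lambda_n,u_n)\to z$, $d_n=d(z,z_n)>0$ and $\|\alpha^n\|_{>k}=o(d_n)$. Set $v_n=u_n\circ\Psi_{\alpha^n}$. Along a subsequence,
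\[
\frac{\alpha^n}{d_n}\to\alpha\in\RR^k,\qquad\frac{\lambda_n-\lambda}{d_n}\to\mu,\qquad w_n:=\frac{v_n-u}{d_n}\rightharpoonup w\text{ in }H^1_0 .
\]
Moreover $w\in H$, $(\alpha,\mu,w)\ne0$, and
\begin{equation}\label{eq:lin}
B(w,\varphi)+\ell_\alpha(\varphi)=\mu\int b(u)\varphi\quad(\varphi\in H),\qquad p\int b(u)w+\int|u|^p\dv Y_\alpha=0 .
\end{equation}
\end{proposition}
\begin{proof}
Subtracting the equations, we get for $\varphi\in H^1_0$
\begin{equation}\label{eq:diff}
\int A_n\nabla w_n\cdot\nabla\varphi-W_nw_n\varphi
=\int\frac{\lambda_nJ_{\alpha^n}-\lambda}{d_n}b(u)\varphi-\frac{\mathbf a_{\alpha^n}(x,\nabla u)-\mathbf a_0(\nabla u)}{d_n}\cdot\nabla\varphi ,
\end{equation}
where $A_n\approx\omega_{v_n}\le|\nabla u|^{p-2}$ and $W_n\approx V_{v_n}\le|u|^{p-2}$. These coefficients converge to those of $B$, locally uniformly on $R$ and on $R\cap\{u\ne0\}$ respectively. The latter is an open set of full measure. So $w\in H$ by lower semicontinuity. For $\varphi\in H$, the part of the left hand side outside a large compact subset of this set is uniformly small, by the Cauchy--Schwarz inequality. This proves the first equation. The second comes from $\int J_{\alpha^n}|v_n|^p=1$.

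Suppose that $(\alpha,\mu,w)=0$. Testing \eqref{eq:diff} with $w_n$ and using the definition of $d_n$, we find $\liminf\int W_nw_n^2>0$. Away from $\Sigma$ this integral tends to zero by Rellich's theorem. Near $x_0\in\Sigma$, Lemma \ref{l:hardy} gives $\int_{B_\ep}W_n(w_n-\kappa_n)^2\le C\ep^p$.

If $x_0\in\partial\Omega$ or $\int_{B_\ep}W_n=\infty$, then $\kappa_n=0$. Otherwise we test \eqref{eq:diff} with a cutoff $\zeta\ge0$ in $B_\ep$, equal to $1$ on $B_{\ep/2}$. Since $w_n\rightharpoonup0$ and there is no critical point on the support of $\nabla\zeta$, we obtain $\int W_nw_n\zeta\to0$. As $\int W_n\zeta$ stays away from zero,
\[
\kappa_n^2\int W_n\zeta\le2\int W_n(w_n-\kappa_n)^2\zeta+o(1).
\]
In all cases $\limsup\int W_nw_n^2\le C\ep^p$, which is a contradiction for small $\ep$.
\end{proof}

\section{Regularity and stability of critical curves}

For a function $y$ we write $\sigma=|\nabla y|^{p-2}\nabla y$, $s=|\sigma|$, and $\nu=\sigma/s$ where $s>0$. At such points take coordinates with $\nu=(0,1)$, and put $m_{ij}=|\nabla y|^{p-2}y_{ij}$. Then $\partial_1\sigma=(m_{11},(p-1)m_{12})$ and $\partial_2\sigma=(m_{12},(p-1)m_{22})$. Therefore
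\begin{equation}\label{eq:frame}
\begin{gathered}
\tr(D\sigma)^2=m_{11}^2+2(p-1)m_{12}^2+(p-1)^2m_{22}^2\approx|D\sigma|^2,\\
\tr(D\sigma)^2-s^{-1}((\sigma\cdot\nabla)\sigma)\cdot\nabla s=m_{11}^2+(p-1)m_{12}^2\approx s^2|\nabla\nu|^2 .
\end{gathered}
\end{equation}

\begin{lemma}\label{l:growth}
Let $|\Delta_py|\le L$ and $s\le L$ in the unit disc. If every circle $|x|=r<1$ contains a critical point, then $s(x)\le C(L,p)|x|$.
\end{lemma}
\begin{proof}
Otherwise there are $y_j$ and radii $r_j\to0$ with $\sup_{B_{r_j}}s_j=jr_j$ and $\sup_{B_r}s_j\le jr$ for $r>r_j$. The fields $\sigma_j(r_jx)/(jr_j)$ subconverge to the field $\sigma$ of a nonconstant entire $p$-harmonic function with a critical point on every circle $|x|=r$. This contradicts Proposition \ref{p:man}.
\end{proof}

Let $Q_r=(-r,r)^2$. We say that $(y,D)$ is \emph{$\delta$-flat} if:
\begin{itemize}
\item $\Delta_py=F(y)$ in $Q_5$, with $F$ smooth and $|F-1|+|F'|\le\delta$;
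\item $\|y-|x_2|^{p'}/p'\|_{C^1(Q_5)}\le\delta$;
\item $D$ is open, and $y=0$, $\nabla y=0$ on $\partial D\cap Q_5$.
\end{itemize}
Removing the strip $|x_2|\le2\delta^{p-1}$ from $Q_5$ leaves an upper and a lower part. They contain no critical points, so each lies either in $D$ or outside $D$.

\begin{lemma}\label{l:flat}
Let $(y,D)$ be $\delta$-flat, with $\delta=\delta(p)$ small.
\begin{itemize}
\item[(i)] If both parts lie in $D$ (respectively outside $D$), then $\nabla y=0$ in $Q_4\setminus D$ (respectively in $Q_4\cap D$).
\item[(ii)] If only the lower part lies in $D$, there is a graph $\Gamma=\{x_2=\gamma(x_1)\}$ in the strip, with $|\gamma'|\le1/10$, such that in $Q_3\setminus\Gamma$, for $t=x_2-\gamma(x_1)$,
\begin{equation}\label{eq:ridge}
y\approx|t|^{p'},\qquad (\operatorname{sign}t)\,\partial_2y\approx|\nabla y|\approx|t|^{p'-1},\qquad|D^2y|\lesssim|t|^{p'-2}.
\end{equation}
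The side $t<0$ lies in $D$ and the side $t>0$ outside $D$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $G$ be either $\{s>0\}\cap D$ or $\{s>0\}\setminus D$. Let $e\in\RR^2$ and $Z=\partial_ey-|\nabla y|^p$. We claim that, if $\delta$ and $\sup_GZ^-$ are small in terms of $|e|$, then $Z\ge0$ in $G\cap Q_4$.

With $L=\dv(A(\nabla y)\nabla\,\cdot\,)$ we have $L\partial_ey=F'\partial_ey$ and $L|\nabla y|^p=p\tr(D\sigma)^2+pF's|\nabla y|$. By \eqref{eq:frame} and $\dv\sigma=F$, it follows that $LZ\le-c<0$ in $G$. Let $\phi=Z^-\chi_G$ and let $\zeta$ be a cutoff. Since $Z=0$ on $\partial G\cap Q_5$, we can test with $(\phi-\ep)^+\zeta^2$ and let $\ep\to0$. Using $|\nabla y|^{p-2}\gtrsim1$ and $\phi\lesssim|\nabla y|$, we get
\[
\int|\nabla\phi|^2\zeta^2+\phi\zeta^2\lesssim\int|\nabla y|^{p-2}\phi^2|\nabla\zeta|^2\lesssim\int\phi^p|\nabla\zeta|^2 .
\]
Let $I_i$ be the integral of $\phi^p$ over $Q_{4+2^{-i}}$. Interpolating $L^p$ between $L^1$ and $L^l\supset H^1_0$ gives $I_{i+1}\le C^{i+1}I_i^{\kappa}$, where $\kappa\to(p+1)/2>1$ as $l\to\infty$. So $I_i\to0$ if $I_0$ is small, and the claim is proved.

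If $G$ lies in the strip, the claim with $e=0$ shows that $G\cap Q_4$ is empty. This is (i).

In case (ii), fix a small $\ep$, and take $\delta$ small in terms of $\ep$. We use $e=(\pm1/\ep,6)$ outside $D$ and $e=(\pm1/\ep,-6)$ in $D$. The $C^1$ function $y_+=y\chi_{Q_5\setminus D}$ then satisfies $|\partial_1y_+|\le6\ep\,\partial_2y_+$ in $Q_4$, and it vanishes on the lower part. So $y_+\ge0$, and $\{y_+>0\}$ is the epigraph of a $6\ep$-Lipschitz function. Likewise $y_-=y\chi_D\geq0$, and $\{y_->0\}$ is a subgraph. The two graphs coincide, because $y$ cannot vanish on an open set.

Lemma \ref{l:growth}, applied at points of $\Gamma$, gives $s\lesssim|t|$. Now rescale by the factor $|t|$ around the point of $\Gamma$ with the same abscissa. As $\ep,\delta\to0$, any limit has $\partial_1y=0$, $\Delta_py=1$ and $\sigma=0$ on $x_2=0$, so that $s=|x_2|$. Hence $s\ge|t|/2$ for small $\ep,\delta$. Integration and Schauder estimates give \eqref{eq:ridge}.
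\end{proof}

Next we show that the solution on either side alone determines the curve in a Lipschitz way.

\begin{lemma}\label{l:stab}
Let $\Delta_py=F(y)$ and $\Delta_p\tilde y=\tilde F(\tilde y)$ in $Q_2$, with $F,\tilde F$ as above. Assume \eqref{eq:ridge} for $y$ and $\tilde y$, with $1/10$-Lipschitz graphs $|\gamma|,|\tilde\gamma|\le1/2$. Given $\vartheta>0$, there is $C$ such that, if $\eta$ is small and
\[
\|y-\tilde y\|_{L^2(Q_2\cap\{x_2>\gamma\})}+\|F-\tilde F\|_\infty\le\eta,\qquad\|y-\tilde y\|_{L^\infty(Q_2)}\le\eta^\vartheta,
\]
then $|\gamma-\tilde\gamma|\le C\eta$ on $[-1/2,1/2]$. The same holds with $\{x_2<\gamma\}$ in place of $\{x_2>\gamma\}$.
\end{lemma}
\begin{proof}
Let $y_+,\tilde y_+$ be the parts of $y,\tilde y$ above their graphs, extended by zero. By \eqref{eq:ridge}, $|\gamma-\tilde\gamma|\lesssim\eta^{\vartheta/p'}$ and $|y_+-\tilde y_+|\lesssim\eta^\vartheta$. Around a point at height $t\ge\eta^{\vartheta/(2p')}$, the difference $y-\tilde y$ solves an equation which is uniformly elliptic at scale $t$. The local boundedness estimate gives
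\begin{equation}\label{eq:whit}
|y-\tilde y|\lesssim\eta/t\qquad\text{for }\eta^{\vartheta/(2p')}\le t\le1/2,\ |x_1|\le1 .
\end{equation}
We choose in this order $M\ge p'$ large in terms of $\vartheta$, $K_1$ large, $\beta$ small, $K$ large, and finally $\eta$ small. Set
\[
\varrho=1-x_1^2,\qquad\tau=K\eta\varrho^{-M},\qquad\theta=K_1\tau/\varrho .
\]
Let $\varrho_0\approx\eta^{1/(M+1)}$ be the value of $\varrho$ at which $\tau=3\beta\varrho$. In $W=\{\varrho>\varrho_0,\ |t|<\beta\varrho\}$ we consider the barriers
\[
U_\kappa(x)=(1-\theta)\,y_+(x_1,x_2+\tau+\kappa),\qquad0\le\kappa\le1/2 .
\]
They increase with $\kappa$, and $\tilde y_+\le U_{1/2}$ in $W$.

We check that $\tilde y_+\le U_0$ on $\partial W$. On the bottom, $\tilde y_+=0$. On the two vertical sides, $U_0-y_+\gtrsim(\beta\varrho_0)^{p'}\gg\eta^\vartheta$. On the top,
\[
U_0-y\ge(c-CK_1\beta)\,\tau(\beta\varrho)^{p'-1},
\]
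which exceeds the bound \eqref{eq:whit} for $K$ large.

Suppose that $\tilde y_+\le U_0$ fails in $W$. By continuity, for a suitable $\kappa$ the maximum $m$ of $\tilde y_+-U_\kappa$ satisfies $0<m<\eta$. It is attained at an interior point $x$. There $\tilde y_+>0$, so $\nabla U_\kappa=\nabla\tilde y\ne0$. Both functions are smooth near $x$, and $\Delta_p\tilde y\le\Delta_pU_\kappa$.

Let $\bar x$ be the shifted point and $\bar t$ its height. From $U_\kappa\le\tilde y_+\lesssim(\beta\varrho)^{p'}$ we get $\bar t\lesssim\beta\varrho$. Differentiating $U_\kappa$ and using \eqref{eq:ridge},
\[
\Delta_pU_\kappa\le(1-\theta)^{p-1}F(y(\bar x))+C\big(|\tau'|+\bar t|\tau''|+\bar t|\theta'|+\bar t^2|\theta''|\big).
\]
The last term is at most $C_M(K_1^{-1}+\beta)\theta$, so $\Delta_pU_\kappa\le F(y(\bar x))-(p-1)\theta/2$. On the other hand,
\[
\Delta_p\tilde y(x)\ge F(y(\bar x))-\eta-\delta(m+\theta).
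\]
Since $\theta\ge K_1K\eta$ and $\delta$ is small, this is a contradiction.

Thus $\tilde y_+\le U_0$, which gives $\tilde\gamma\ge\gamma-C\eta$ on $[-1/2,1/2]$. The $L^2$ bound was used only through \eqref{eq:whit}, so we may exchange $y$ and $\tilde y$. The lower side is treated by reflection.
\end{proof}

Now let $z\in\cZ$ have $R$ disconnected. Then $\RR^2\setminus\overline{R_0}$ has a bounded component $D\Subset\Omega$. Its boundary is a nontrivial continuum of critical points, contained in $\partial R_0$. By Lemma \ref{l:growth}, $|u(x)-u(x')|\lesssim|x-x'|^{p'}$ on $\partial D$. Since $p'>2$, the connected set $u(\partial D)$ is null. So $u$ is a constant $c$ on $\partial D$, and $c\ne0$ by Lemma \ref{l:zero}. Changing the sign of $u$, we assume $c>0$.

\begin{lemma}\label{l:point}
After a rigid motion and a dilation, a positive multiple $y$ of $c-u$ satisfies the hypotheses of Lemma \ref{l:flat}(ii) with this $D$, and with $\delta/2$ in place of $\delta$. Moreover $R_0\cap Q_3=Q_3\cap\{t>0\}$.
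\end{lemma}
\begin{proof}
Near $\partial D$, $y=c-u$ solves $\dv\sigma=f$ with $f=\lambda b(u)\in C^1$. By mollification,
\[
\dv((\sigma\cdot\nabla)\sigma)=\tr(D\sigma)^2+\sigma\cdot\nabla f .
\]
We test with $\zeta/\max(s,\ep)$, where $\zeta\geq0$ is a cutoff, and let $\ep\to0$. By \eqref{eq:frame}, $s|\nabla\nu|^2$ is integrable near $\partial D$. Since $\mathcal H^1(\partial D)>0$, by \cite[Section 2.4.3]{EG} there is $x_0\in\partial D$ with $r^{-1}\int_{B_r(x_0)}s|\nabla\nu|^2\to0$.

By Lemma \ref{l:growth}, the functions $f(x_0)^{1-p'}r^{-p'}y(x_0+rx)$ subconverge in $C^1_{loc}$ to an entire solution of $\Delta_py=1$. The convergence is $C^2$ where the limit has $s>0$, so $\nabla\nu=0$ there. On each component of $\{s>0\}$ we get $s=x\cdot\nu+\mathrm{const}$, so each component is a half-plane. Their union is dense and misses the origin. Hence the limit is $|x_2|^{p'}/p'$, up to a rotation.

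So a suitable rescaling is $\delta/2$-flat. Since $x_0\in\partial D\cap\partial R_0$, Lemma \ref{l:flat}(i) shows that exactly one of the two parts lies in $D$. After a reflection it is the lower one. The side $t>0$ of $Q_3$ is connected, has no critical points and meets $R_0$.
\end{proof}

\section{Critical curves do not separate for almost every domain}\label{s:conn}

Let $\cZ^*$ be the set of $z\in\cZ$ with $R$ disconnected, for which $D$ as above can be chosen with $c>0$. We fix such a choice for each $z$. To the metric of $\cZ^*$ we add $\|\chi_D-\chi_{D'}\|_{L^1}+|c-c'|$. The space remains separable.

Fix $z\in\cZ^*$ and the coordinates of Lemma \ref{l:point}. If $z_n\to z$ in $\cZ^*$, the same multiples $y_n$ of $c_n-u_n$ satisfy the hypotheses of Lemma \ref{l:flat}(ii) for large $n$. We call $\gamma_n$ their graphs. We say that $(\alpha,w)\in\cS$ is \emph{attained} if there are $z_n\to z$ in $\cZ^*$ and $h_n\to0^+$ with
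\[
\|\alpha^n-h_n\alpha\|+|\lambda_n-\lambda|+|c_n-c|=o(h_n),\qquad\frac{v_n-u}{h_n}\rightharpoonup w\text{ in }H^1_0 .
\]
In this case $(u_n-u)/h_n\to\dot w:=w-Y_\alpha\cdot\nabla u$ in $L^2_{loc}(\Omega)$. By interpolation with the $C^{1,\alpha}$ bounds, $|u_n-u|\lesssim h_n^{2\vartheta}$ on $Q_5$ for a fixed $\vartheta\in(0,1/2)$.

\begin{lemma}\label{l:codim}
For each $m$, $\cS$ has an $m$-dimensional subspace in which no nonzero element is attained.
\end{lemma}
\begin{proof}
By \eqref{eq:ridge}, $|\nabla u|^{p-2}\approx|t|^{2-p'}$ in $Q_3$. We distinguish two cases.

\smallskip
\emph{The case $p>3/2$.} Let $\Gamma'=\Gamma\cap\{|x_1|\le1/2\}$. If $(\alpha,w)$ is attained, Lemma \ref{l:stab} gives $|\gamma_n-\gamma|\lesssim h_n$. So $|v_n-c_n|\lesssim h_n^{p'}$ on $\Gamma'$, while $u=c$ there. Hence $w$ has zero trace on $\Gamma'$. It is therefore enough to show that the traces of $w$, for $(\alpha,w)\in\cS$, span an infinite dimensional space.

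Suppose not. Then $G_g(\varphi)=\int_{\Gamma'}g\varphi$ vanishes on all these $w$, for $g$ in an infinite dimensional subspace of $L^2(\Gamma')$. Lemmas \ref{l:dual} and \ref{l:bd} give $\phi_g\in H$ with $B(\phi_g,\cdot)=G_g$ and $\phi_g=0$ in $R_0$. So $\phi_g$ has zero trace on $\Gamma'$, and it belongs to the kernel of $B$ on $\{\varphi\in H:\varphi|_{\Gamma'}=0\}$. This kernel has finite dimension, hence so does the space of the functionals $G_g$. But $p'<3$, so $H\supset C_c^\infty(Q_3)$ and $g\mapsto G_g$ is injective. This is a contradiction.

\smallskip
\emph{The case $p\le3/2$.} Now $\int_{Q_3}|t|^{-1}|\nabla\varphi|^2<\infty$ for $\varphi\in H$. So $\nabla\varphi\to0$ in $L^2$ along a sequence of graphs parallel to $\Gamma$ and tending to it. Thus the trace of $\varphi$ on $\Gamma\cap Q_3$ is constant.

Choose small disjoint closed squares $Q^1,\dots,Q^m\subset Q_1$ centered on $\Gamma$. Let $K$ be their union, and note that $R_0\setminus K$ is connected. We claim that each function $\psi_i=\chi_{Q^i\cap R_0}\partial_2u$ lies in the closure in $L^2(K)$ of $\{\dot w:(\alpha,w)\in\cS\}$.

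Let $g\in L^2(K)$ be orthogonal to this space. By Lemmas \ref{l:dual} and \ref{l:bd} there is $\phi\in H$ with $B(\phi,\varphi)=\int_Kg\varphi$ and $\phi=0$ in $R_0\setminus K$. Its constant trace on $\Gamma$ is therefore zero. Let $\zeta$ be a cutoff in $Q_2$, equal to $1$ near $Q^i$ and to $0$ on the other squares. By \eqref{eq:ridge}, $\zeta\chi_{R_0}\partial_2u\in H$, and so
\[
\int_Kg\psi_i=\int_{Q^i\cap R_0}A(\nabla u)\nabla\partial_2u\cdot\nabla\phi-\lambda(p-1)|u|^{p-2}\partial_2u\,\phi=0 .
\]
Indeed, $\partial_2u$ solves the linearized equation above $\Gamma$ with bounded flux, and $\phi\chi_{Q^i\cap R_0}\in H^1_0(Q_2\cap R_0)$. The claim follows.

Choose $(\alpha^{(i)},w^{(i)})\in\cS$ with $\|\dot w^{(i)}-\psi_i\|_{L^2(K)}<\ep$. For small $\ep$ these pairs are linearly independent. Suppose that a combination of them is attained, with coefficients $M_i$ normalized by $\max|M_i|=|M_l|=1$. We apply Lemma \ref{l:stab} in the rescaled square $Q^l$, twice, with $\eta=Cm\ep h_n$.

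Below $\Gamma$ we compare $y$ with $y_n$, and find $|\gamma_n-\gamma|\le Cm\ep h_n$ at the central abscissa. Above we compare $y(x_1,x_2+M_lh_n)$ with $y_n$, and find $|\gamma_n-\gamma+M_lh_n|\le Cm\ep h_n$. The constant does not depend on $\ep$, so these bounds are incompatible for small $\ep$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:conn}]
Fix $z\in\cZ^*$. Take a subspace $\mathcal V$ as in Lemma \ref{l:codim}, of dimension $\dim\cN+3$, and $k$ so large that its elements have $\alpha\in\RR^k$. Let $\mathcal T$ be the space of $(\alpha,\mu,w,\dot c)\in\RR^k\times\RR\times H\times\RR$ solving the first equation in \eqref{eq:lin}. Its dimension is at most $k+\dim\cN+2$, and it contains $\mathcal V$, with $\mu=\dot c=0$. Hence there is a bounded linear map $\Pi:\RR^k\times\RR\times L^2\times\RR\to\RR^{k-1}$ whose kernel in $\mathcal T$ lies in $\mathcal V$.

Transporting functions to the reference domain, we write $\Pi(z')$ for its value at $(a'_1,\dots,a'_k,\lambda',u'\circ\Phi_{a'},c')$. We claim that for some $C$
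\begin{equation}\label{eq:thin}
d(z,z')+|c'-c|\le C\big(|\Pi(z')-\Pi(z)|+\|a'-a\|_{>k}\big)
\end{equation}
for all $z'\in\cZ^*$ within distance $1/C$ of $z$. Otherwise take a sequence violating this, and divide the differences by the left hand side. By Proposition \ref{p:sec} they subconverge to a nonzero element of $\mathcal T\cap\ker\Pi$. This is an attained element of $\mathcal V$, which is impossible.

Inequality \eqref{eq:thin} survives small changes of $\Pi$, so $\Pi$ can be taken from a fixed countable family. Therefore $\cZ^*$ is a countable union of sets on each of which, for some $k$, $(a_1,\dots,a_k)$ is a Lipschitz function of $\Pi(z)\in\RR^{k-1}$ and of $(a_j)_{j>k}$. Extend this function as a Lipschitz function. The corresponding parameters $a$ then lie in a $\sigma$-compact set whose sections, for fixed $(a_j)_{j>k}$, are Lipschitz images of $\RR^{k-1}$ in $\RR^k$. By Fubini's theorem this set is null.
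\end{proof}

\section{Discreteness, simplicity and nonresonance}\label{s:main}

For $z\in\cZ$ set
\[
\xi_j(z)=\frac1p\,\partial_{\alpha_j}\Big|_{\alpha=0}\int g_\alpha(x,\nabla u)-\lambda J_\alpha|u|^p,\qquad
\Theta_k(z)=(a_j,\xi_j(z))_{j\le k}\in\RR^k\times\RR^k .
\]
We call $z'$ a \emph{$k$-neighbor} of $z$ if $a'_j=a_j$ for all $j>k$. We say that $z$ is \emph{$k$-regular} if $d(z,z')\lesssim\|a'-a\|$ for all $k$-neighbors close to $z$.

\begin{lemma}\label{l:iso}
For each $z$ and $k$ there is a space $T(z)\subset\RR^k\times\RR^k$, of dimension at most $k$, with the following property. For $k$-neighbors $z_n$ as in Proposition \ref{p:sec}, $(\Theta_k(z_n)-\Theta_k(z))/d_n$ converges to an element $(\alpha,\dot\xi)$ of $T(z)$, and $\mu=p\sum_j\xi_j(z)\alpha_j$. If $R$ is connected, then for all large $k$ there is $C$ such that
\begin{equation}\label{eq:ctrl}
d(z,z')\le C|\Theta_k(z')-\Theta_k(z)|\quad\text{for all $k$-neighbors within distance $1/C$.}
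\end{equation}
\end{lemma}
\begin{proof}
The formula for $\mu$ is \eqref{eq:lin} with $\varphi=u$. In the first order expansion of $\xi_j$ in $(\nabla u,u)$, the remainder is bounded by $\int\omega_v|\nabla(v-u)|^2+V_v(v-u)^2\le d^2$. So the limit exists and, for $\alpha'\in\RR^k$,
\[
\alpha'\cdot\dot\xi=\ell_{\alpha'}(w)-\frac\mu p\int|u|^p\dv Y_{\alpha'}+\mathcal Q(\alpha,\alpha'),
\]
where $\mathcal Q$ is the symmetric form of second derivatives in $\alpha$. Let $T(z)$ consist of the pairs $(\alpha,\dot\xi)$ given by this formula, for all solutions of \eqref{eq:lin}. If $(\alpha',\mu',w')$ is a second solution, then
\[
\alpha'\cdot\dot\xi=\mu'\int b(u)w+\mu\int b(u)w'-B(w,w')+\mathcal Q(\alpha,\alpha').
\]
This is symmetric in the two solutions. So $T(z)$ is isotropic for the standard symplectic form, and its dimension is at most $k$.

If $R$ is connected, Lemma \ref{l:bd} with $K=\emptyset$ shows that, for large $k$, the forms $\ell_\alpha$ with $\alpha\in\RR^k$ separate the points of $\cN$. If \eqref{eq:ctrl} failed, Proposition \ref{p:sec} would give a nonzero limit with $\alpha=0$ and $\dot\xi=0$. Then $\mu=0$, $w\in\cN$ and $\ell_{\alpha'}(w)=0$ for all $\alpha'\in\RR^k$. Hence $w=0$, a contradiction.
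\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Since $\cZ$ is $\sigma$-compact and $d$ is continuous, \eqref{eq:ctrl} and $k$-regularity define Borel subsets of $\cZ$. Their projections to the parameter space are analytic, hence measurable, and Fubini's theorem applies to them.

\smallskip
\emph{Discreteness.} Fix $k$ and $C$. Split the set of $z$ satisfying \eqref{eq:ctrl} into countably many Borel pieces of diameter less than $1/C$. Fix a piece and $(a_j)_{j>k}$. Then $\Theta_k$ is injective on this section. By \eqref{eq:ctrl} and Lemma \ref{l:iso}, the contingent cone of the image at $\Theta_k(z)$ lies in $T(z)$. If $z$ is not $k$-regular, the same two facts give a nonzero vertical vector in $T(z)$. By Lemma \ref{l:sard}, this occurs only for a null set of $(a_1,\dots,a_k)$.

Together with Theorem \ref{th:conn} and Lemma \ref{l:iso}, this shows that, for almost every $a$, every $z$ over $a$ is $k$-regular for all large $k$. Taking $a'=a$, we see that $z$ is isolated among the triples over $a$. By compactness only finitely many of them have $\lambda\le\Lambda$.

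\smallskip
\emph{Simplicity.} The $k$-regular points split into countably many Borel pieces on each of which $d(z,z')\lesssim\|a'-a\|$ for $k$-neighbors. Given two pieces, let $E$ be the set of $a$ over which they contain points $z_1,z_2$ with the same eigenvalue and with $\xi_j(z_1)\ne\xi_j(z_2)$ for some $j\le k$. By the formula for $\mu$, the contingent cone at $a$ of a section of $E$ is orthogonal to $(\xi_j(z_1)-\xi_j(z_2))_{j\le k}$. So the sections have no density points, and $E$ is null.

Thus, for almost every $a$, two normalized eigenfunctions $u_1,u_2$ with the same eigenvalue have the same $\xi_j$ for all $j$. By density, the same derivatives agree for every $C^1$ field $Y$. Take $Y$ supported near a boundary point which is critical for neither function. With $\mathbf n$ the outer normal, integration by parts shows that the derivative is
\[
-\frac1{p'}\int_{\partial\Omega_a}|\nabla u_i|^p\,Y\cdot\mathbf n .
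\]
After a change of sign, $u_1$ and $u_2$ therefore have the same Cauchy data on an arc.

Their difference, extended by zero across this arc, solves a linear equation as in Proposition \ref{p:uc} in the union of $\{\nabla u_1\ne0\}$ and a small disc. Indeed, the principal part is comparable to $(|\nabla u_1|+|\nabla u_2|)^{p-2}$, and the potential is bounded by $C|u_1|^{p-2}$. The set $\{\nabla u_1\ne0\}$ is dense, and it is connected by Theorem \ref{th:conn}. Hence $u_1=u_2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Density follows by multiplying all the $X_j$ by a small constant. If two consecutive Ljusternik--Schnirelman eigenvalues coincided, their normalized eigenfunctions would form a set of genus at least two, against simplicity.

Let $\lambda$ not be an eigenvalue. Dividing by the norm and passing to the limit, we see that the solutions of $-\Delta_pu=\lambda b(u)+tg$, $0\le t\le1$, are bounded. For $t=0$ the degree is odd by Borsuk's theorem, which gives (i). For (ii), nontrivial solutions tending to zero would, once normalized, subconverge to an eigenfunction with eigenvalue $\lambda$.
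\end{proof}

\begin{thebibliography}{99}
\bibitem{Al} G. Alessandrini, Strong unique continuation for general elliptic equations in 2D, J. Math. Anal. Appl. 386 (2012).
\bibitem{An} A. Anane, Simplicit\'e et isolation de la premi\`ere valeur propre du $p$-laplacien avec poids, C. R. Acad. Sci. Paris 305 (1987).
\bibitem{BR} P. Binding, B. Rynne, Variational and non-variational eigenvalues of the $p$-Laplacian, J. Differential Equations 244 (2008).
\bibitem{Bo} V. Bobkov, Non-Ljusternik--Schnirelman eigenvalues of the pure $p$-Laplacian exist, arXiv:2604.01138.
\bibitem{BNT} M.-M. Boureanu, B. Noris, S. Terracini, Sub and supersolutions, invariant cones and multiplicity results for $p$-Laplace equations, arXiv:1210.2274.
\bibitem{BL} L. Brasco, E. Lindgren, Uniqueness of extremals for some sharp Poincar\'e--Sobolev constants, Trans. Amer. Math. Soc. 376 (2023).
\bibitem{Ca} L. Caffarelli, A Harnack inequality approach to the regularity of free boundaries I, Rev. Mat. Iberoamericana 3 (1987).
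\bibitem{CM} A. Cianchi, V. Maz'ya, Second-order two-sided estimates in nonlinear elliptic problems, Arch. Ration. Mech. Anal. 229 (2018).
\bibitem{CFG} M. Cuesta, D. de Figueiredo, J.-P. Gossez, The beginning of the Fu\v cik spectrum for the $p$-Laplacian, J. Differential Equations 159 (1999).
\bibitem{DS} L. Damascelli, B. Sciunzi, Regularity, monotonicity and symmetry of positive solutions of $m$-Laplace equations, J. Differential Equations 206 (2004).
\bibitem{EG} L. C. Evans, R. Gariepy, Measure Theory and Fine Properties of Functions, CRC Press, 1992.
\bibitem{FNSS} S. Fu\v c\'ik, J. Ne\v cas, J. Sou\v cek, V. Sou\v cek, Spectral Analysis of Nonlinear Operators, Lecture Notes in Math. 346, Springer, 1973.
\bibitem{Ho} H. Hofer, Variational and topological methods in partially ordered Hilbert spaces, Math. Ann. 261 (1982).
\bibitem{Le} P. Le, An improved strong comparison principle for singular $p$-Laplace equations, with applications, arXiv:2609.07877.
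\bibitem{Li} G. Lieberman, Boundary regularity for solutions of degenerate elliptic equations, Nonlinear Anal. 12 (1988).
\bibitem{Lq} P. Lindqvist, On the equation $\dv(|\nabla u|^{p-2}\nabla u)+\lambda|u|^{p-2}u=0$, Proc. Amer. Math. Soc. 109 (1990).
\bibitem{Ma} J. Manfredi, $p$-harmonic functions in the plane, Proc. Amer. Math. Soc. 103 (1988).
\bibitem{Mt} P. Mattila, Geometry of Sets and Measures in Euclidean Spaces, Cambridge Univ. Press, 1995.
\bibitem{Me} C. Mercuri, Unique continuation, nonexistence and bubbling for the critical $p$-Laplace equation II: the degenerate elliptic case and higher dimensions, arXiv:2611.06694; see also arXiv:2609.34204 for $1<p<2$.
\bibitem{Mi} A. M. Micheletti, Perturbazione dello spettro dell'operatore di Laplace, in relazione ad una variazione del campo, Ann. Scuola Norm. Sup. Pisa 26 (1972).
\bibitem{PSU} A. Petrosyan, H. Shahgholian, N. Uraltseva, Regularity of Free Boundaries in Obstacle-Type Problems, Amer. Math. Soc., 2012.
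\bibitem{ST} J.-C. Saut, R. Temam, Generic properties of nonlinear boundary value problems, Comm. Partial Differential Equations 4 (1979).
\bibitem{To} P. Tolksdorf, Regularity for a more general class of quasilinear elliptic equations, J. Differential Equations 51 (1984).
\bibitem{Uh} K. Uhlenbeck, Generic properties of eigenfunctions, Amer. J. Math. 98 (1976).
\end{thebibliography}

\end{document}
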